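\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\lss}{\lesssim_*}
\newcommand{\rin}{\rho^{\mathrm{in}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\underline{\textit{#1}}\par\nopagebreak\smallskip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
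\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Derivation of the Batchelor--Green rheology]{Rigorous Derivation of the Time-Dependent Batchelor--Green Model from a Random System of Rigid Spheres in Stokes Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the time-dependent Batchelor--Green model of a semi-dilute suspension from the motion of about $N$ rigid spheres without inertia in a three-dimensional Stokes flow. The spheres interact through the exact no-slip boundary value problem. Their initial positions are random, and no separation is imposed beyond non-overlap. We present two results, both on arbitrary finite time intervals. For radii between $N^{-1/2}$ and $N^{-1/3}$, up to logarithms, we prove propagation of chaos towards the transport-Stokes system. For volume fractions $N^{-1/200}\le\phi\le(\ln N)^{-A_0}$ we determine all trajectories and the fluid velocity with an error $o(\phi^2)$. At this accuracy the stress contains Einstein's term and a second term which depends on the history of the flow through the pair correlation. We show that the pair correlation of the particles converges to the solution of the Batchelor--Green equation. The proof stops the dynamics when a relative position leaves a neighbourhood of its mean-field value, expands the hydrodynamic interaction in clusters, and evaluates the resulting singular sums by a law of large numbers.
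\end{abstract}

\maketitle

\section{Introduction}

Suspensions of rigid particles form a class of interacting particle systems in which the interaction is transmitted by a fluid. This interaction has long range, is not a sum over pairs, and is singular at contact. On large scales a suspension behaves like a fluid with a modified constitutive law. Einstein \cite{Ein} computed the modification to first order in the volume fraction $\phi$. Batchelor and Green \cite{BG1,BG2} computed the second order. They observed that it depends on the distribution of close pairs, and that this distribution is itself changed by the flow. The goal of this paper is to derive their model, in time-dependent form, from the motion of the individual spheres. On $\R^3$ it reads
\begin{equation}\label{BG}
\begin{cases}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \dv u=0,\\[1mm]
-\dv\big((2+5\phi\rho)Du+\phi^2\Sigma\big)+\nabla P=f+\rho g,\\[1mm]
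\partial_tp+u\cdot\nabla_xp+\dv_\xi\big(\cV(\xi,\nabla u)\,p\big)=0,\qquad |\xi|>2,\\[1mm]
\displaystyle\Sigma=\rho^2\Big(5+\lim_{r\to\infty}\int_{2<|\xi|<r}\cN(\xi)\,p(t,x,\xi)\,d\xi\Big)Du .
\end{cases}
\end{equation}
Here $\rho$ is the particle density, $u$ the velocity, $Du$ its symmetric gradient, $f$ a body force and $g\in\R^3$ the gravity. The function $p(t,x,\xi)$ is the correlation of pairs whose separation is $\xi$ in units of the radius. The coefficients $\cV$ and $\cN$ come from the problem of two spheres in a linear flow and are defined in \eqref{VN} below.

The static part of this theory, in which the positions of the particles are prescribed, is well understood. The second order term of the effective viscosity was analysed by G\'erard-Varet and Hillairet \cite{GVH}, the Batchelor--Green formula was justified by G\'erard-Varet \cite{GV}, and expansions to all orders were obtained by Duerinckx and Gloria \cite{DG}. In these works the statistics of the configuration are an input.

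Less is known when the particles move. Jabin and Otto \cite{JO} identified the regime in which the interaction is negligible. H\"ofer \cite{Hof} and Mecherbet \cite{Mec} derived the transport-Stokes system, which is the case $\phi=0$ of \eqref{BG}. H\"ofer and Schubert \cite{HS1} included Einstein's correction, and Duerinckx \cite{Due} obtained first order models for particles of general shape. These results require a lower bound on the initial distances which random configurations typically violate, as is pointed out in \cite{HS2}. For point particles interacting through the Oseen tensor, propagation of chaos was obtained recently by Bresch, Duerinckx and Jabin \cite{BDJ}. To our knowledge two problems have remained open for rigid spheres without inertia: the mean-field limit for such random data, and the dynamics at order $\phi^2$. They are linked, because the term $\Sigma$ is produced by pairs at distances comparable to the radius, which a separation hypothesis removes.

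We first fix the notation. Let $\cH$ be the space of divergence-free fields in $\dot H^1(\R^3)^3$, with the scalar product $\la w,w'\ra=\int\nabla w:\nabla w'=2\int Dw:Dw'$ and the norm $\|\cdot\|$. Let $\Phi(x)=\frac1{8\pi}\big(\frac{\mathrm{Id}}{|x|}+\frac{x\otimes x}{|x|^3}\big)$ be the Oseen tensor. We fix a smooth radial probability density $\chi$ supported in the unit ball, and put $\chi_r=r^{-3}\chi(\cdot/r)$ and $\Phi_r=\Phi*\chi_r$. Then $|\nabla^k\Phi_r(x)|\le C_k(r+|x|)^{-1-k}$. For a symmetric trace-free field $\sigma$ we write $\cS\sigma=\Phi*\dv\sigma$, so that
\begin{equation}\label{S}
\la\cS\sigma,w\ra=-\int\sigma:Dw\quad(w\in\cH),\qquad D\cS\sigma=\mathrm{p.v.}\,\cM*\sigma-\tfrac15\sigma .
\end{equation}
The kernel $\cM$ is even, homogeneous of degree $-3$, and has zero mean on spheres. The constant $-\frac15$ is the average over $|k|=1$ of the multiplier $\sigma\mapsto-\mathrm{sym}\big(k\otimes(\mathrm{Id}-k\otimes k)\sigma k\big)$.

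Let $R=R_N$ be the radius and $\phi=\frac{4\pi}3NR^3$. The initial centres form a hard-core process of Mat\'ern type. We take a Poisson process $\cP$ of intensity $N\rho_0$ and delete every point which has another point of $\cP$ within distance $2R$. The surviving points are $(x_i)_{i\in I}$. Up to a relative error $O(\phi R)$ their intensity is $N\rin$, where $\rin=\rho_0e^{-8\phi\rho_0}$. With $B_i=\overline{B(X_i,R)}$, the particle system is
\begin{equation}\label{micro}
\begin{cases}
\dot X_i=u_N(t,X_i),\qquad X_i(0)=x_i,\qquad i\in I,\\[1mm]
u_N\in\cH,\qquad Du_N=0\ \text{ in }\bigcup_iB_i,\\[1mm]
\displaystyle\la u_N,w\ra=\int f\cdot w+\frac1N\sum_ig\cdot w(X_i)\quad\text{for all }w\in\cH\text{ with }Dw=0\text{ in }\textstyle\bigcup_iB_i .
\end{cases}
\end{equation}
This is the weak form of the Stokes equations outside the spheres, with no-slip conditions and with the balance of force and torque on each sphere.

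For a set $J$ of balls let $\cW_J$ be the orthogonal complement of the fields that are rigid on each ball of $J$, and let $Q_J$ be the orthogonal projection onto $\cW_J$. Then
\begin{equation}\label{vN}
u_N=v_N-Q_Iv_N,\qquad v_N=\Phi*f+\frac1N\sum_i\Phi_R(\cdot-X_i)g .
\end{equation}
The field $Q_Jw$ depends only on $Dw$ on the balls of $J$. It therefore makes sense for fields $w$ defined only near these balls, and in that case $\la Q_Jw,w'\ra$ means $\la Q_Jw,Q_Jw'\ra$. For two unit balls $J=\{+,-\}$ centred at $\pm\xi/2$, a trace-free matrix $A$, and symmetric trace-free matrices $E,E'$, we define
\begin{equation}\label{VN}
\begin{aligned}
\cV(\xi,A)&=A\xi-(Q_JAx)(\xi/2)+(Q_JAx)(-\xi/2),\\
E':\cN(\xi)E&=\frac9{32\pi^2}\big\la(Q_J-Q_+-Q_-)Ex,\,E'x\big\ra .
\end{aligned}
\end{equation}

We compare \eqref{micro} with an intermediate system in which the particles, and the close pairs, move independently in the transport-Stokes flow:
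\begin{equation}\label{inter}
\begin{cases}
\partial_tY^0(t,x)=u^0(t,Y^0(t,x)),\qquad Y^0(0,x)=x,\\
\rho^0(t)=Y^0(t)_\#\rho_0,\qquad u^0=\Phi*(f+\rho^0g),\\
\partial_t\xi(t;x,\zeta)=\cV\big(\xi(t;x,\zeta),\nabla u^0(t,Y^0(t,x))\big),\qquad\xi(0;x,\zeta)=\zeta,\quad|\zeta|>2 .
\end{cases}
\end{equation}
Let $p(t,Y^0(t,x),\cdot)$ be the image of the Lebesgue measure on $\{|\zeta|>2\}$ under $\xi(t;x,\cdot)$. It solves the third equation of \eqref{BG} with velocity $u^0$ and initial value $1$. From now on $\Sigma$ denotes the last line of \eqref{BG} evaluated at $(\rho^0,u^0,p)$. Expanding the second line of \eqref{BG} up to order $\phi^2$ gives the limiting system
\begin{equation}\label{limit}
\begin{cases}
\partial_tY(t,x)=u(t,Y(t,x)),\qquad Y(0,x)=x,\qquad\rho(t)=Y(t)_\#\rin,\\
u=v+\cS\big(5\phi\rho Dv+\phi^2\sigma^0\big),\qquad v=\Phi*(f+\rho g),\\
\sigma^0=5\rho^0D\cS(5\rho^0Du^0)+\Sigma .
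\end{cases}
\end{equation}
By Proposition \ref{prop:limit}, its solution satisfies the first two lines of \eqref{BG} up to a stress of order $\phi^3$.

\begin{assumption}\label{ass}
The probability density $\rho_0$ is Lipschitz and compactly supported, $T>0$, and $f\in C_c^\infty([0,T]\times\R^3)^3$. With a sufficiently large absolute constant $A_0$, the radius satisfies $\phi\le(\ln N)^{-A_0}$ and $NR^2\ge(\ln N)^{A_0}$.
\end{assumption}

Our main result is the following.

\begin{theorem}\label{main}
Let Assumption \ref{ass} hold. Then \eqref{micro} almost surely has a unique solution on $[0,T]$, the spheres never touch, and the following hold as $N\to\infty$.
\begin{enumerate}
\item[(a)] With $\eps=\phi+(NR^2)^{-1}+N^{-1/20}$,
\[
\mathbb P\Big(\sup_{t\le T}\max_{i\in I}|X_i(t)-Y^0(t,x_i)|>\eps^{9/10}\Big)\to0 .
\]
\item[(b)] If in addition $\phi\ge N^{-1/200}$, then for every $\eta>0$,
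\[
\mathbb P\Big(\sup_{t\le T}\max_{i\in I}|X_i(t)-Y(t,x_i)|>\eta\,\phi^2\Big)\to0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The error in (b) is of smaller order than the Batchelor--Green term. There is no restriction on $T$ or on the size of the data. The case $g=0$ of neutrally buoyant spheres stirred by $f$ is included. The exponents $1/20$ and $1/200$ are not optimized. We do not treat a fixed $\phi>0$, nor radii below $N^{-1/2}$, and we obtain no rate in (b).
\end{remark}

\begin{corollary}[Propagation of chaos in the weak sense]\label{chaos}
Let Assumption \ref{ass} hold, and fix $l\in\mathbb N$ and $t\le T$. The joint law of the positions at time $t$ of $l$ particles, chosen uniformly at random from $I$, converges weakly to $\rho^0(t)^{\otimes l}$.
\end{corollary}

The probabilistic strategy resembles that of Chen, Gvozdik and Li on the degenerate Keller--Segel system \cite{CGL}, which builds on \cite{BP,LP}. There one stops the particle system when it departs from an independent intermediate system and expands the singular interaction around the intermediate trajectories. A law of large numbers then takes the place of a Lipschitz constant. For the fluid we use reflections written as orthogonal projections, as in \cite{Luke,Hof2}, and the expansion in clusters that underlies the static theory \cite{BG2,GV,DG}.

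The first new point is the choice of the stopped quantity. The particles deviate from \eqref{inter} by about $\phi$, which in (b) is much larger than the distance between neighbours. A bound on this deviation says nothing about the microstructure. We therefore stop on \emph{relative} positions. We prove that each of them differs from its mean-field value by a small multiple of its own length, plus $R$ times a power of $\ln N$. In particular the clusters present at time zero never merge. The motion inside a large cluster need not be known, because all our bounds are uniform in the gaps and polynomial in the size of the cluster.

The second new point is the identification of the evolving microstructure and of its contribution to the stress. It also gives the following result.

\begin{theorem}[Convergence of the fluid velocity and of the pair correlation]\label{fields}
Under the assumptions of Theorem \ref{main} (b), for every ball $B\subset\R^3$, every $t\le T$ and every $\vartheta\in C_c(\R^3\times\R^3)$, we have in probability
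\begin{gather*}
\phi^{-2}\int_0^T\|u_N(s)-u(s)\|_{L^2(B)}\,ds\to0,\\
\frac1{N^2R^3}\sum_{i\ne j}\vartheta\Big(X_i(t),\frac{X_i(t)-X_j(t)}R\Big)\to\iint\vartheta(x,\xi)\,\rho^0(t,x)^2\,p(t,x,d\xi)\,dx .
\end{gather*}
\end{theorem}

Section \ref{sec:models} contains the solvability of the three systems. Parts (a) and (b) of Theorem \ref{main} are proved in Sections \ref{sec:first} and \ref{sec:second}, and Theorem \ref{fields} in Section \ref{sec:fields}.

We write $a\ls b$ or $a=O(b)$ if $|a|\le Cb$, with $C$ depending only on $\rho_0,f,g,T$. We write $a\lss b$ or $a=O_*(b)$ if $|a|\le C(\ln N)^cb$ with an absolute exponent $c$. Finitely many such exponents occur, and $A_0$ is chosen larger than $1000$ times each of them. For large $N$, every factor hidden in $\lss$ is then at most $\eps^{-1/100}$.

\section{Particle models \eqref{micro}, \eqref{inter} and \eqref{limit}}\label{sec:models}

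We begin with the estimates on the projections that are used throughout. They are uniform in the gaps between the balls.

\begin{lemma}\label{lem:proj}
Let $J$ consist of $n$ disjoint balls of radius $R$. Put $d_J(z)=\min_{j\in J}|z-X_j|$ and $U_J=\{d_J<4nR\}$.
\begin{enumerate}
\item[(i)] If $w$ is divergence-free in $U_J$, then $\|Q_Jw\|\le Cn^4R^{3/2}\|\nabla w\|_{L^\infty(U_J)}$.
\item[(ii)] If $w\in\cW_J$, $k\le2$, and either $r\ge R$ or $d_J(z)\ge8nR$, then
\[
|\nabla^k(\chi_r*w)(z)|\le Cn^8R^{3/2}\|w\|\,(r+d_J(z))^{-2-k}.
\]
In the second case $r=0$ is allowed.
\item[(iii)] Let $A,A'$ be trace-free, with symmetric parts $E,E'$. For a single ball, $\la Q_jAx,A'x\ra=5|B_j|\,E:E'$, and for $|y-X_j|\ge8R$,
\[
D(Q_jAx)(y)=-5|B_j|\,\cM(y-X_j)E+O\big(|E|R^4|y-X_j|^{-4}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Start with the balls $B(X_j,2R)$. Whenever two balls intersect, replace them by one ball which contains both and whose radius is the sum of their radii. This ends with disjoint balls $B(y_k,r_k)\subset U_J$ with $\sum r_k\le2nR$, and each $B_j$ lies in some $\overline{B(y_k,r_k-R)}$. On $B(y_k,r_k)$ we have $w-w(y_k)=\curl a_k$, where
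\[
a_k(x)=\int_0^1s\,\big(w(y_k+s(x-y_k))-w(y_k)\big)\times(x-y_k)\,ds .
\]
Let $\omega_k$ be a cut-off at scale $R$ between the radii $r_k-R$ and $r_k$. The field $\tilde w=\sum_k\curl(\omega_ka_k)\in\cH$ differs from $w$ by a constant on each $B_j$. It satisfies $|\nabla\tilde w|\le Cn^2\|\nabla w\|_{L^\infty(U_J)}$, and its support has volume at most $Cn^3R^3$. Since $Q_Jw=Q_J\tilde w$, (i) follows.

(ii) For a unit vector $e$,
\begin{equation}\label{dual}
e\cdot(\chi_r*w)(z)=\la w,\Phi_r(\cdot-z)e\ra=\la w,Q_J\Phi_r(\cdot-z)e\ra .
\end{equation}
Differentiate in $z$ and apply (i).

(iii) The first formula is the classical stresslet $\frac{20\pi}3R^3E$ of a sphere in a straining flow \cite{KK}. For the second, use \eqref{dual} and replace the derivative of $\Phi(\cdot-y)e$ with respect to $y$ by its linearization at $X_j$. The remainder is estimated by (i).
\end{proof}

\begin{proposition}[Solvability of problem \eqref{micro}]\label{prop:micro}
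Consider $n$ initially disjoint balls of radius $R$ which move with the velocities $(v-Q_Iv)(X_i)$. Here $v=\Phi*F$, and the force $F=F(t,X)$ is bounded in $L^1\cap L^\infty$, continuous in $t$ and smooth in $X$. There is a unique solution on $[0,T]$. Its gaps have a positive lower bound that depends only on $n$, $R$, $T$, the bound on $F$, the smallest initial gap and $\max|X_i(0)|$.
\end{proposition}

\begin{proof}
A field in $\cW_j$ solves the Stokes equations outside $B_j$. Consider the system
\begin{equation}\label{refl}
w_i+Q_i\sum_{j\ne i}w_j=-Q_iv,\qquad w_i\in\cW_i .
\end{equation}
After each $w_i$ is translated to the origin, the off-diagonal operators are compact and depend smoothly on the positions, by interior regularity. If the right-hand side vanishes, then $\sum w_j$ is orthogonal to every $\cW_i$ and hence zero. Each $w_i$ then solves the Stokes equations in all of $\R^3$, so $w_i=0$. Thus \eqref{refl} is uniquely solvable, its solution is smooth in the positions, and $\sum w_i=-Q_Iv$. This gives existence and uniqueness up to the first contact.

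To exclude contact we test the equation with a field that dilates the configuration. This is the multiplier method of \cite{Hil,HSa}, where inertial particles are treated. Rescale to $R=1$ and put $w=v-Q_Iv$. In this proof the constants may depend on the quantities listed in the statement. Since $\|w\|\le\|v\|\le C$, the velocities and the positions are bounded.

Call a pair $e=\{i,j\}$ close if its gap $\gamma=\gamma_e=|X_i-X_j|-2$ is smaller than $\gamma_0=10^{-4}$. Let $x_e$ be its midpoint. The balls $B(x_e,\frac13)$ are disjoint, and each meets only the two spheres of its pair. Take coordinates $(y,z)\in\R^2\times\R$ centred at $x_e$, with the $z$-axis along $X_i-X_j$. The fluid occupies $|z|<H(y)$, where $H=\frac\gamma2+1-\sqrt{1-|y|^2}$ is comparable to $\gamma+|y|^2$. Let $q(s)=\frac12(3s-s^3)$ for $|s|\le1$ and $q(s)=\operatorname{sign}s$ otherwise. Define
\[
a_e(x)=\tfrac12x_e\times(x-x_e)+\tfrac14q(z/H)\,(X_i-X_j)\times(x-x_e).
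\]
On $B_i$ this differs from $\frac12X_i\times x$ by a constant vector, and likewise on $B_j$. A constant vector is the gradient of a linear function. By subtracting from $\frac12X_i\times x$ the gradients of cut-off linear functions, we obtain a smooth potential $a_i$ with $\curl a_i=X_i$ and $a_i=a_e$ on $B_i\cap B(x_e,\frac15)$ for all close $e\ni i$.

Outside the balls $B(x_e,\frac1{10})$ the spheres are uniformly separated. We can therefore glue these potentials to a compactly supported potential $a$ which equals $a_i$ on $B_i$ and $a_e$ on $B(x_e,\frac1{10})$. The field $\Theta=\curl a$ equals $X_i$ on $B_i$. It is bounded in $W^{1,\infty}$ outside the sets $G_e=\{|y|<\frac1{20},\ |z|<H\}$.

In $G_e$, with primes denoting horizontal components,
\[
\Theta'=x_e'+\tfrac12(z^2-H^2)\nabla\pi(y),\qquad\nabla\pi=\tfrac34(2+\gamma)\,y\,H^{-3},
\]
where $\pi$ is radial and vanishes at $|y|=\frac1{20}$. We have $|\Theta|\le CH^{-1/2}$, so $\Theta$ is bounded in $L^1$. All first derivatives of $\Theta$ other than $\partial_z\Theta'=z\nabla\pi$ are $O(H^{-1})$, so their norm in $L^2(G_e)$ is $O(|\ln\gamma|^{1/2})$. For the remaining derivative we integrate by parts in $z$ and then in $y$:
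\[
\int_{G_e}z\nabla\pi\cdot\partial_zw'=\int H\nabla\pi\cdot\big(w'(y,H)+w'(y,-H)\big)\,dy+\int\pi\,\dv_y\Big(\int_{-H}^Hw'\,dz\Big)dy .
\]
Since $w$ is rigid on both spheres, the first integral vanishes after integration in the angle. Since $\dv w=0$, the angular mean of $\dv_y\int w'dz$ is $-\dot\gamma$. The right-hand side is therefore $\alpha(\gamma)\dot\gamma$, where
\[
\alpha(\gamma)=-\int\pi\,dy=\frac38(2+\gamma)\int_{|y|<1/20}\frac{|y|^2}{H^3}\,dy
\]
is comparable to $1/\gamma$. As $\Theta$ is rigid on every ball, $\la w,\Theta\ra=\int F\cdot\Theta$ is bounded. Hence $\mathcal E=\sum_{e\text{ close}}\int_{\gamma_e}^{\gamma_0}\alpha$ satisfies $\dot{\mathcal E}\le C(1+\mathcal E)$. Gr\"onwall's inequality bounds $\mathcal E$, and with it every $\ln(1/\gamma_e)$.
\end{proof}

\begin{proposition}[Solvability of problem \eqref{inter}]\label{prop:inter}
Problem \eqref{inter} has a unique solution on $[0,T]$. Uniformly in $t$, the density $\rho^0$ is Lipschitz and compactly supported, $u^0\in W^{2,\infty}$, and $Y^0$ is bi-Lipschitz with Lipschitz gradient $F=\nabla_xY^0$. Moreover:
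\begin{enumerate}
\item[(i)] $|\cV(\xi,A)-A\xi|\ls|A|$ and $|\cN(\xi)-25\cM(\xi)|\ls|\xi|^{-4}$ for $|\xi|>2$. For $|\xi|\ge2+\theta$ we have $|\nabla_\xi\cV|\le C_\theta|A|$ and $|\nabla\cN|\le C_\theta|\xi|^{-4}$.
\item[(ii)] $|\xi(t;x,\zeta)-F(t,x)\zeta|\ls1$, and $|\xi(t;x,\zeta)|$ is comparable to $|\zeta|$. For every $\theta>0$ there is $\theta'>0$ such that $|\zeta|\ge2+\theta$ implies $|\xi(t;x,\zeta)|\ge2+\theta'$.
\item[(iii)] The limit defining $\Sigma$ exists and is bounded. With $E(t,x)=Du^0(t,Y^0(t,x))$,
\begin{equation}\label{Lag}
\Sigma(t,Y^0(t,x))=\rho_0(x)^2\Big(5+\int\big[\cN(\xi(t;x,\zeta))\one_{|\zeta|>2}-25\cM(F\zeta)\one_{|F\zeta|>1}\big]d\zeta\Big)E(t,x),
\end{equation}
and the integrand is $O((1+|\zeta|)^{-4})$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first two lines of \eqref{inter} are the transport-Stokes system \cite{Hof,Mec}. Its solvability is also the case $\phi=0$ of the iteration in the next proof. A bounded integrable density gives a Lipschitz field $u^0$. Hence $Y^0$ is bi-Lipschitz and $\rho^0$ is Lipschitz, and then $\nabla^2u^0=\nabla\Phi*\nabla(f+\rho^0g)$ is bounded.

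By Lemma \ref{lem:proj} with $n=2$, the functions $\cV-A\xi$ and $\cN$ are bounded up to contact. They are smooth for $|\xi|>2$ by \eqref{refl}. For large $|\xi|$, Lemma \ref{lem:proj} shows that the off-diagonal operators in \eqref{refl} are $O(|\xi|^{-3})$ and that their derivatives in $\xi$ are $O(|\xi|^{-4})$. The Neumann series gives the bounds on the derivatives. It also gives $Q_J-Q_+-Q_-=-Q_+Q_--Q_-Q_++O(|\xi|^{-6})$ on linear fields. By Lemma \ref{lem:proj} (iii), each of the two products contributes $25(\frac{4\pi}3)^2E':\cM(\xi)E+O(|\xi|^{-4})$ to the scalar product in \eqref{VN}. This proves (i).

The first two claims in (ii) follow from (i) and Gr\"onwall's inequality. For the last one, apply Proposition \ref{prop:micro} with $n=2$ on the time intervals where $|\xi|\le3$, taking for $v$ a divergence-free cut-off of the linear flow.

The bound on the integrand in (iii) follows from (i) and (ii). Integrate it over $\{|F\zeta|<r\}$. The term with $\cM$ vanishes, because $\det F=1$ and $\cM$ has zero spherical means. Replacing this domain by $\{|\xi(t;x,\zeta)|<r\}$ in the term with $\cN$ costs $O(1/r)$. Letting $r\to\infty$ gives \eqref{Lag}.
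\end{proof}

\begin{proposition}[Solvability of problem \eqref{limit}]\label{prop:limit}
Problem \eqref{limit} has a unique solution with a measure-preserving flow $Y$. The field $\nabla v$ is bounded and log-Lipschitz, and
\begin{equation}\label{modulus}
|u(t,x)-u(t,y)|+|Y(t,x)-Y(t,y)|\ls|x-y|+N^{-1}.
\end{equation}
The pair $(\rho,u)$ satisfies the first two lines of \eqref{BG} with $\phi^2\Sigma$ replaced by $\phi^2\Sigma+\Sigma'$, where $\sup_t\|\Sigma'\|_{L^2}\ls\phi^3$.
\end{proposition}

\begin{proof}
The field $\sigma^0$ is bounded and compactly supported, because $\rho^0Du^0$ is Lipschitz. The kernels of $\rho\mapsto\nabla v$ and of $\cS$ are homogeneous of degree $-2$, so they map $L^1\cap L^\infty$ to bounded log-Lipschitz functions. Hence, for any measure-preserving $Y$, the field $u$ given by \eqref{limit} is bounded and divergence-free, with modulus of continuity $Cr(1+\phi\ln_+\frac1r)$.

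Let two such maps differ by at most $\delta\le\frac12$. Write the convolutions as integrals against $\rin$ and split them at distance $2\delta$ from the singularity. The fields $v$ then differ by $O(\delta)$, and the fields $\nabla v$ and $\cS(\rho Dv)$ by $O(\delta\ln\frac1\delta)$. The Picard iteration on flows therefore converges to a unique fixed point by Osgood's lemma, as for the planar Euler equation \cite[Chapter 2]{MP}. Since $\phi\ln N\le1$, the modulus of continuity gives \eqref{modulus}.

The same bounds give $|Y-Y^0|\ls\phi$. As $\rho^0$ is Lipschitz, $\rho-\rho^0$ and $\nabla(v-u^0)$ are $O(\phi)$ uniformly. Finally,
\[
\Sigma'=5\phi^2\rho^0D\cS(5\rho^0Du^0)-5\phi\rho\,D(u-v),
\]
and this is $O(\phi^3)$ in $L^2$ because $D\cS$ is bounded on $L^2$.
\end{proof}

\section{Convergence in Probability at Leading Order}\label{sec:first}

Put $\ell=N^{-1/20}$ and $L=\eps^{-1/10}$. Join two initial centres if their distance is at most $LR$, and call the connected components \emph{clusters}. The clusters are sets of labels and do not change in time. We abbreviate $Y_i^0=Y^0(t,x_i)$.

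\begin{proposition}[Error estimates between \eqref{micro} and \eqref{inter}]\label{prop:first}
There is an event $\Omega_N$ with $\mathbb P(\Omega_N)\to1$ on which, for large $N$, all $t\le T$ and all $i,j\in I$,
\begin{gather}
|X_i-Y_i^0|+\|\nabla(v_N-u^0)\|_{L^\infty}\lss\eps,\label{abs}\\
|(X_i-X_j)-(Y_i^0-Y_j^0)|\lss\eps|x_i-x_j|+R .\label{rel}
\end{gather}
\end{proposition}

The proof needs two lemmas. We cover $\operatorname{supp}\rho_0$ by $O(\ell^{-3})$ disjoint cubes $K$ of side $\ell$, with centres $y_K$.

\begin{lemma}[Law of large numbers for the initial centres]\label{lem:lln}
With probability tending to one, the following statements hold. They define $\Omega_N$.
\begin{enumerate}
\item[(i)] $\#\cP\ls N$, and $\#(\cP\cap B(z,r))\ls Nr^3+\ln N$ for all $z$ and $r$.
\item[(ii)] Every cluster has at most $\ln N$ elements.
\item[(iii)] $\big|N^{-1}\#\{i:x_i\in K\}-\int_K\rin\big|\ls\ell^4$ for every $K$.
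\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply Chernoff's bound to the dyadic cubes of side at least $N^{-1/3}$ that meet the support. For (ii), count spanning trees. The expected number of connected sets of $n$ points is at most $N(C\phi L^3)^{n-1}$, and $\phi L^3\le\eps^{7/10}$. Take $n=\lceil\ln N\rceil$.

For (iii), a point $x$ survives with probability $\exp(-N\int_{B(x,2R)}\rho_0)=e^{-8\phi\rho_0(x)}+O(\phi R)$. The survival of two points at distance larger than $4R$ is independent. By the Mecke formula \cite{LaP}, the normalized count has variance $O(\ell^3/N)$. These variances sum to $O(1/N)$, while $\ell^4=N^{-1/5}$, so Chebyshev's inequality concludes.
\end{proof}

Suppose that at some time the positions satisfy
\begin{equation}\label{count}
\#I\ls N,\qquad\#\{i:|X_i-z|\le r\}\ls Nr^3+\ln N\quad\text{for all }z,r .
\end{equation}
Put $d_i=R+|X_i-z|$. Summation over dyadic shells gives, for $m\in\{1,2\}$ and $r_0\ge R$,
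\begin{gather}
\frac1N\sum_{d_i\le r}d_i^{-m}\ls r^{3-m}+\frac{\ln N}{NR^m},\qquad\frac1N\sum_id_i^{-m}\ls1,\label{sum1}\\
R^3\sum_{d_i\ge r_0}d_i^{-3}\lss\phi+\frac{R^3}{r_0^3},\qquad R^3\sum_{d_i\ge r_0}\min\{d_i^{-2},rd_i^{-3}\}\lss\phi r+\frac{R^3}{r_0^2}.\label{sum2}
\end{gather}

\begin{lemma}\label{lem:quad}
Work on $\Omega_N$ at a time when \eqref{count} holds. Let $Z$ be $Y^0(t)$ or $Y(t)$, and put $\rho^Z=Z_\#\rin$ and $\delta_Z=\max_i|X_i-Z(x_i)|$. Let $k$ be a kernel with $|\nabla^jk(x)|\ls(R+|x|)^{-m-j}$ for $j=0,1$, and let $a$ be bounded and log-Lipschitz. Then, uniformly in $z$,
\[
\Big|\frac1N\sum_ik(z-X_i)a(X_i)-k*(a\rho^Z)(z)\Big|\ \
\begin{cases}
\ls\delta_Z+\ell+\dfrac{\ln N}{NR}&\text{if }m=1,\ a=1,\\[3mm]
\lss\delta_Z+\ell+\dfrac1{NR^2}&\text{if }m=2 .
\end{cases}
\]
\end{lemma}

\begin{proof}
Both terms are bounded, so we may assume $\delta_Z\le1$. Put $d=\delta_Z+C\ell$. By \eqref{modulus}, or by the Lipschitz bound on $Y^0$, we have $|X_i-Z(y)|\le d$ whenever $x_i$ and $y$ lie in the same cube. The cubes with $\operatorname{dist}(z,Z(K))\le3d$ contribute $O(d^{3-m}+\ln N/(NR^m))$ to either term. This follows from \eqref{sum1} and the boundedness of $\rho^Z$.

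On any other cube the distances $|z-X_i|$ and $|z-Z(y)|$ are all comparable. There the values of $k$ differ by $O(d|z-Z(y)|^{-m-1})$, the values of $a$ by $O(d\ln N)$, and the two masses by $O(\ell^4)$. We sum over these cubes, using that $Z$ preserves the Lebesgue measure. The result is $O(d)$ in the first case and $O(d\ln N)$ in the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:first}]
Let $\Lambda$ be twice the bi-Lipschitz constant of $Y^0$ on $[0,T]$. Define the stopping time
\[
\tau=T\wedge\inf\Big\{t:\ \frac{|X_i(t)-X_j(t)|}{|x_i-x_j|}\notin(\Lambda^{-1},\Lambda)\ \text{ for some }i,j\text{ in different clusters}\Big\}.
\]
We work on $\Omega_N$ and on $[0,\tau]$. If two particles lie in $B(z,r)$, then either they belong to the same cluster or $|x_i-x_j|\le2\Lambda r$. Hence Lemma \ref{lem:lln} (i) and (ii) give \eqref{count}. By \eqref{sum1}, $\|v_N\|_{W^{1,\infty}}\ls1$.

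\step{Step 1 Reflections between clusters.}
Different clusters $J,J'$ are at distance at least $LR/\Lambda$, which is much larger than $R\ln N$. By Lemma \ref{lem:proj}, for $w\in\cW_{J'}$,
\begin{equation}\label{coupling}
R^{3/2}\|\nabla w\|_{L^\infty(U_J)}+\|Q_Jw\|\lss\kappa_{JJ'}\|w\|,\qquad\kappa_{JJ'}=\sum_{i\in J,\ j\in J'}\frac{R^3}{|X_i-X_j|^3}.
\end{equation}
By \eqref{sum2}, $\sum_{J'\ne J}\kappa_{JJ'}\lss\phi+L^{-3}\ls L^{-3}$. The system
\begin{equation}\label{clusters}
w_J=-Q_J\Big(v_N+\sum_{J'\ne J}w_{J'}\Big),\qquad w_J\in\cW_J,
\end{equation}
is therefore a contraction for the norm $\max_J\|w_J\|$. The field $v_N+\sum w_J$ is rigid on every ball and differs from $v_N$ by an element of $\cW_I$, so it equals $u_N$. Moreover,
\begin{equation}\label{wJ}
\|w_J\|\lss R^{3/2},\qquad\Big\|\nabla\sum_{J'\ne J}w_{J'}\Big\|_{L^\infty(U_J)}\lss L^{-3}.
\end{equation}

\step{Step 2 Estimate of the individual trajectories.}
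Since $u_N$ is rigid on $B_i$, we have $\dot X_i=(\chi_R*u_N)(X_i)$. Lemma \ref{lem:proj} (ii) and \eqref{wJ} give
\begin{equation}\label{decay}
|\nabla^k(\chi_R*w_J)(z)|\lss R^3(R+d_J(z))^{-2-k}.
\end{equation}
By \eqref{sum1}, $\sum_J|\chi_R*w_J|\lss\phi$. Put $\delta_0=\max_i|X_i-Y_i^0|$. We apply Lemma \ref{lem:quad} with $k=\Phi_R$ and $k=\nabla\Phi_R$, and use $|\rin-\rho_0|\ls\phi\rho_0$. This gives
\[
\|v_N-u^0\|_{L^\infty}\le C\delta_0+O_*(\eps),\qquad\|\nabla(v_N-u^0)\|_{L^\infty}\lss\delta_0+\eps .
\]
Hence $|\dot X_i-\dot Y_i^0|\le C\delta_0+O_*(\eps)$, and Gr\"onwall's inequality proves \eqref{abs} on $[0,\tau]$.

\step{Step 3 Estimate of the relative positions.}
Let $|z-z'|=r$. In \eqref{decay} use $k=1$ if $2r\le R+d_J(z)$, and $k=0$ otherwise. This shows that
\[
|\chi_R*w_J(z)-\chi_R*w_J(z')|\lss R^3\sum_{y\in\{z,z'\}}\min\big\{(R+d_J(y))^{-2},\,r(R+d_J(y))^{-3}\big\}.
\]
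By \eqref{sum2}, for $r_0\ge R$,
\begin{equation}\label{incr}
\sum_{J:\ R+d_J(z),\,R+d_J(z')\ge r_0}|\chi_R*w_J(z)-\chi_R*w_J(z')|\lss\phi r+R^3r_0^{-2}.
\end{equation}
Put $b=X_i-X_j$ and $b^0=Y_i^0-Y_j^0$. By \eqref{abs} and \eqref{incr} with $r_0=R$,
\[
\dot b=u^0(X_i)-u^0(X_j)+O_*(\eps|b|+R).
\]
Since $u^0\in W^{2,\infty}$, expansion around the intermediate trajectories gives
\[
\big|u^0(X_i)-u^0(X_j)-u^0(Y_i^0)+u^0(Y_j^0)\big|\ls|b-b^0|+\delta_0|b^0| .
\]
Therefore $|\dot b-\dot b^0|\le C|b-b^0|+O_*(\eps|x_i-x_j|+R)$, and Gr\"onwall's inequality proves \eqref{rel} on $[0,\tau]$.

For $i,j$ in different clusters we have $R\le|x_i-x_j|/L$, so the right-hand side of \eqref{rel} is $o(|x_i-x_j|)$. The ratios in the definition of $\tau$ thus stay in a compact subset of $(\Lambda^{-1},\Lambda)$. It follows that $\tau=T$. In particular \eqref{count}--\eqref{incr} hold on all of $[0,T]$.
\end{proof}

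\begin{proof}[Proof of Theorem \ref{main} (a) and Corollary \ref{chaos}]
Solvability is Proposition \ref{prop:micro}, and (a) follows from \eqref{abs}. Together with Lemma \ref{lem:lln} (iii), this shows that $\#I/N\to1$ and that the empirical measure of the $X_i(t)$ converges weakly to $\rho^0(t)$ in probability. The law of $l$ particles sampled without replacement differs from the $l$-th tensor power of the empirical measure by at most $l^2/\#I$ in total variation. The corollary follows.
\end{proof}

\section{Convergence in Probability at Second Order}\label{sec:second}

From now on $\phi\ge N^{-1/200}$. Then
\[
\phi\le\eps\le2\phi,\qquad(NR^2)^{-1}\le\ell\le\phi^{10},
\]
and $L$ is comparable to $\phi^{-1/10}$. Put $\delta(t)=\max_i|X_i(t)-Y(t,x_i)|$.

\begin{proposition}[Error estimates between \eqref{micro} and \eqref{limit}]\label{prop:second}
Fix $\theta\in(0,1)$. With probability tending to one, for all $t\le T$,
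\[
\|\chi_R*u_N(t)-u(t)\|_{L^\infty}\le C\delta(t)+\phi^2\big(C\theta+\eta_N(t)\big).
\]
Here $C$ does not depend on $\theta$ or $N$, and $\int_0^T\eta_N\,dt$ is bounded by a deterministic sequence that tends to zero.
\end{proposition}

The proof rests on a law of large numbers for pairs and on the fact that isolated pairs follow \eqref{inter}. For distinct $x,y\in\cP$ put
\[
\mu(x,y)=N^{-1}(R+|x-y|)^{-3}.
\]
Call the pair \emph{near} if $|x-y|\le LR$, and \emph{far} otherwise. Call it \emph{crowded} if a third point of $\cP$ lies within distance $LR$ of $x$ or of $y$, and \emph{isolated} otherwise. An isolated near pair with $|x-y|>2R$ is a cluster. An isolated far pair consists of two clusters with one element each.

The stress exerted by a pair of the intermediate system is described by
\begin{equation}\label{k}
\mathbf k(t;x,y)=\begin{cases}
0,&|x-y|\le2R,\\
R^{-3}\cN\big(\xi(t;x,\tfrac{x-y}R)\big)E(t,x),&2R<|x-y|\le LR,\\
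25\,\cM\big(Y^0(t,x)-Y^0(t,y)\big)E(t,y),&|x-y|>LR .
\end{cases}
\end{equation}
By Proposition \ref{prop:inter}, $|\mathbf k|\ls N\mu$. For a function $b$ on $\cP$ we write
\[
[b]=\max_K\frac1{N\ell^3}\sum_{x\in\cP\cap K}|b(x)| .
\]

\begin{lemma}[Law of large numbers for pairs]\label{lem:pairs}
With probability tending to one,
\begin{equation}\label{stat}
\Big[\sum_y\mu(\cdot,y)\Big]\lss1,\qquad\Big[\sum_{y\,\mathrm{crowded}}\mu(\cdot,y)\Big]\lss\phi L^3,\qquad\Big[\sum_{2R<|\cdot-y|<(2+\theta)R}\mu(\cdot,y)\Big]\ls\theta .
\end{equation}
Moreover, the sums $T_K(t)=N^{-2}\sum_{x\in\cP\cap K}\sum_{y\ne x}\mathbf k(t;x,y)$ satisfy
\begin{equation}\label{TK}
\int_0^T\max_K\ell^{-3}\Big|T_K(t)-\int_K\sigma^0(t,Y^0(t,x))\,dx\Big|\,dt\ls L^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Consider a sum $S=N^{-1}\sum h$ over ordered pairs or triples of distinct points of $\cP$ whose first point lies in a set $K$. Suppose that $|h|$ is bounded by a constant times the product of $\mu$ over the edges of a spanning tree. By the Mecke formula, $\Var S$ is a finite sum of integrals in which two such tuples share at least one point. The resulting graph is connected and has at most four edges. We integrate along a spanning tree rooted in $K$, using $\int\mu(x,y)N\rho_0(y)\,dy\ls\ln N\le\phi^{-1}$. Every other edge is bounded by $\sup\mu\ls\phi^{-1}$. This gives
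\begin{equation}\label{var}
\Var S\ls N^{-1}|K|\,\phi^{-4}.
\end{equation}
The sum of these variances over all cubes is $O(N^{-0.98})$. With probability tending to one, $S$ is therefore within $N^{-2/5}=N^{-1/4}\ell^3$ of its mean for every cube. If $h$ depends on $t$, the same bound holds for the time integral of the largest deviation.

For $h=\mu$ the mean is $O(\ell^3\ln N)$. If $h$ is restricted to $2R<|x-y|<(2+\theta)R$, the mean is $O(\theta\ell^3)$. For $h=\mu(x,y)(\mu(x,z)+\mu(y,z))$ it is $O(\ell^3\ln^2N)$. Since
\begin{equation}\label{ind}
\one_{|x-z|\le LR}\ls\phi L^3\mu(x,z),
\end{equation}
these three bounds give \eqref{stat}.

It remains to compute $\E T_K=\int_K\rho_0(x)\int\mathbf k(t;x,y)\rho_0(y)\,dy\,dx$. The near part of the inner integral is
\[
\rho_0(x)\int_{2<|\zeta|<L}\cN(\xi(t;x,\zeta))\,d\zeta\;E(t,x)+O(LR\ln L).
\]
In the far part we change variables by $Y^0$. We obtain the convolution of $25\cM$ with the Lipschitz field $\rho^0Du^0$ at the point $Y^0(t,x)$, with the set $Y^0(t,B(x,LR))$ removed. This set agrees with the ellipsoid $Y^0(t,x)+FB(0,LR)$ up to a layer of thickness $O(L^2R^2)$. Since $\cM$ is homogeneous and has zero spherical means, the far part equals
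\[
25\,\big(\mathrm{p.v.}\,\cM*(\rho^0Du^0)\big)(Y^0(t,x))-25\rho_0(x)\int_{|\zeta|<L}\cM(F\zeta)\one_{|F\zeta|>1}\,d\zeta\;E(t,x)+O(LR).
\]
By \eqref{S}, $25\,\mathrm{p.v.}\,\cM*(\rho^0Du^0)=5D\cS(5\rho^0Du^0)+5\rho^0Du^0$. The tail of the integral in \eqref{Lag} is $O(1/L)$. Hence
\[
\rho_0(x)\int\mathbf k(t;x,y)\rho_0(y)\,dy=\sigma^0(t,Y^0(t,x))+O(1/L),
\]
and \eqref{TK} follows.
\end{proof}

\begin{lemma}\label{lem:track}
On $\Omega_N$, let $\{i,j\}$ be an isolated near pair with $|\zeta|\ge2+\theta$, where $\zeta=(x_i-x_j)/R$. Then for large $N$ and all $t\le T$,
\[
\Big|\frac{X_i(t)-X_j(t)}R-\xi(t;x_i,\zeta)\Big|\lss C_\theta L^{-2}.
\]
\end{lemma}

\begin{proof}
Put $J=\{i,j\}$, $A=\nabla u^0(t,Y_i^0)$ and $a=v_N+\sum_{J'\ne J}w_{J'}$. Then $u_N=a-Q_Ja$ by \eqref{clusters}. By \eqref{rel}, $|X_i-X_j|\ls LR$. By \eqref{abs}, $\nabla v_N=A+O_*(\phi)$ on the convex hull of $U_J$. Together with \eqref{wJ} and Lemma \ref{lem:proj}, this gives
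\[
|\chi_R*Q_J(a-Ax)|\lss RL^{-3}.
\]
All other clusters are at distance at least $LR/\Lambda$ from $X_i$ and $X_j$. We use \eqref{incr} with this value of $r_0$ and find
\[
\chi_R*a(X_i)-\chi_R*a(X_j)=A(X_i-X_j)+O_*(\phi LR+RL^{-2}).
\]
Hence $\xi_{ij}=(X_i-X_j)/R$ satisfies $\dot\xi_{ij}=\cV(\xi_{ij},A)+O_*(L^{-2})$. By Proposition \ref{prop:inter}, the curve $\xi(t;x_i,\zeta)$ stays in $\{|\xi|\ge2+\theta'\}$, and $\nabla_\xi\cV$ is bounded on $\{|\xi|\ge2+\theta'/2\}$. Gr\"onwall's inequality and a continuity argument conclude the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:second}]
We work on the intersection of $\Omega_N$ with the event of Lemma \ref{lem:pairs}. Fix $t$, a point $z$ and a unit vector $e$. Put
\[
\lambda=\phi^2,\qquad\Psi=\Phi_\lambda(\cdot-z)e,\qquad\psi_i=(\lambda+|X_i-z|)^{-2}.
\]
By \eqref{rel}, every cluster has diameter $O_*(LR)$, which is smaller than $\lambda\ell$. Hence, for $i\in J$,
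\begin{equation}\label{Psi}
|\nabla\Psi|\ls\psi_i,\qquad|\nabla\Psi-\nabla\Psi(X_i)|\ls\ell\psi_i\qquad\text{on }U_J .
\end{equation}
Again by \eqref{rel}, the particles within distance $r\ge\ell$ of $z$ started in $O(r^3/\ell^3)$ cubes. Summing over dyadic shells, we obtain
\begin{equation}\label{weight}
\frac1N\sum_i\psi_i\,|b(x_i)|\ls[b],\qquad\frac1N\sum_i\psi_i^{3/2}|b(x_i)|\ls[b]\ln N .
\end{equation}
The same bounds hold for sums over $x\in\cP$, with $X_i$ replaced by $Y^0(t,y_K)$, where $K$ is the cube containing $x$.

\step{Step 1 Reduction to a smooth test field.}
We have $|\nabla(\Phi_R-\Phi_\lambda)(x)|\ls\min\{(R+|x|)^{-2},\lambda(R+|x|)^{-3}\}$. By \eqref{dual}, Lemma \ref{lem:proj} (i), \eqref{wJ} and \eqref{sum2},
\[
\sum_J|\chi_R*w_J(z)-\chi_\lambda*w_J(z)|\lss\phi\lambda+R\ls\phi^3 .
\]
Lemma \ref{lem:quad} with $Z=Y(t)$ gives
\begin{equation}\label{vNv}
\|\chi_R*v_N-v\|_{L^\infty}\ls\delta+\ell,\qquad\|\nabla(v_N-v)\|_{L^\infty}\lss\delta+\ell .
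\end{equation}
Since $\sum_Jw_J=-Q_Iv_N$, we arrive at
\begin{equation}\label{red}
e\cdot\chi_R*u_N(z)=e\cdot v(z)-\la Q_Iv_N,\Psi\ra+O(\delta)+O_*(\phi^3).
\end{equation}

\step{Step 2 Expansion in clusters.}
Inserting \eqref{clusters} into itself yields
\[
Q_Iv_N=\sum_JQ_Jv_N-\sum_{J\ne J'}Q_JQ_{J'}v_N-\sum_{J\ne J'}Q_JQ_{J'}\sum_{J''\ne J'}w_{J''}.
\]
We pair this identity with $\Psi$. Recall that $NR^3\ls\phi$, and that $R^3|X_i-X_j|^{-3}\ls\phi\,\mu(x_i,x_j)$ for $i,j$ in different clusters. By \eqref{coupling}, \eqref{wJ}, \eqref{weight} and \eqref{stat}, the last sum contributes
\[
O_*\Big(R^3L^{-3}\sum_i\psi_i\sum_j\phi\,\mu(x_i,x_j)\Big)=O_*(\phi^2L^{-3}).
\]

Consider a term of the second sum for which $J\cup J'$ is not an isolated far pair. Then every pair $(x_i,x_j)$ with $i\in J$ and $j\in J'$ is crowded. By the second bound in \eqref{stat}, these terms contribute $O_*(\phi^3L^3)$ in total.

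In the first sum, consider a cluster that is neither a single particle nor an isolated near pair. Each of its particles belongs to a crowded near pair. By \eqref{ind} and \eqref{stat}, the indicator $b$ of such particles satisfies $[b]\lss(\phi L^3)^2$. Replacing $Q_J$ by $\sum_{i\in J}Q_i$ for all these clusters therefore costs $O_*(\phi^3L^6)$.

All three errors are $O_*(\phi^2/L)$. Thus
\begin{equation}\label{exp}
\la Q_Iv_N,\Psi\ra=I_1+I_2+I_3+O_*(\phi^2/L),
\end{equation}
where
\begin{align*}
I_1&=\sum_i\la Q_iv_N,\Psi\ra,\\
I_2&=\frac12\sum_{(i,j)\text{ isolated, near}}\la(Q_{\{i,j\}}-Q_i-Q_j)v_N,\Psi\ra,\\
I_3&=-\sum_{(i,j)\text{ isolated, far}}\la Q_iQ_jv_N,\Psi\ra ,
\end{align*}
and the sums run over ordered pairs.

\step{Step 3 Estimate of the one-body term $I_1$.}
Near $B_i$ we replace $v_N$ and $\Psi$ by linear fields with gradients $\nabla v(X_i)$ and $\nabla\Psi(X_i)$. By \eqref{vNv}, \eqref{Psi} and Lemma \ref{lem:proj},
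\[
I_1=\frac{5\phi}N\sum_iDv(X_i):D\Psi(X_i)+O_*(\phi(\delta+\ell)).
\]
Lemma \ref{lem:quad} with $m=2$ and $a=Dv$ turns the sum into an integral:
\begin{equation}\label{I1}
I_1=5\phi\int\rho\,Dv:D\Psi+O_*(\phi(\delta+\ell)).
\end{equation}

\step{Step 4 Estimate of the two-body terms $I_2+I_3$.}
In $I_2$ we replace $v_N$ and $\Psi$ by linear fields with gradients $\nabla u^0(t,Y_i^0)$ and $\nabla\Psi(X_i)$. By \eqref{abs} and \eqref{Psi} this costs $O_*(R^3\psi_i\phi)$ for each pair. By \eqref{ind}, \eqref{stat} and \eqref{weight}, the total cost is $O_*(\phi^3L^3)$. The definition \eqref{VN} and scaling then give
\[
I_2=\frac{\phi^2}{N^2}\sum_{(i,j)\text{ isolated, near}}D\Psi(X_i):R^{-3}\cN\Big(\frac{X_i-X_j}R\Big)E(t,x_i)+O_*(\phi^3L^3).
\]
We now replace $(X_i-X_j)/R$ by $\xi(t;x_i,\zeta)$, where $\zeta=(x_i-x_j)/R$. For the pairs with $|\zeta|\ge2+\theta$, Lemma \ref{lem:track} and the bound on $\nabla\cN$ show that this costs $O_*(C_\theta\phi^2L^{-2})$. For the remaining pairs we use only that $\cN$ is bounded. By the last bound in \eqref{stat} and the first bound in \eqref{weight}, they cost $O(\theta\phi^2)$, with no logarithmic factor.

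In $I_3$ we use Lemma \ref{lem:proj} and \eqref{abs}. For a far pair they give
\[
D(-Q_jv_N)(X_i)=\frac{5\phi}N\cM(X_i-X_j)E(t,x_j)+O_*\big(\phi\,\mu(x_i,x_j)/L\big).
\]
The oscillation of $\nabla Q_jv_N$ on $U_{\{i\}}$ is bounded by the same error term. By \eqref{rel} we may replace $X_i-X_j$ by $Y_i^0-Y_j^0$, again with the same error. We apply Lemma \ref{lem:proj} (iii) once more, on $B_i$, and sum with \eqref{weight} and \eqref{stat}. Recalling \eqref{k}, we have shown that
\[
I_2+I_3=\frac{\phi^2}{N^2}\sum_{(i,j)\text{ isolated}}D\Psi(X_i):\mathbf k(t;x_i,x_j)+O(\theta\phi^2)+O_*(C_\theta\phi^2/L).
\]

\step{Step 5 Application of the law of large numbers.}
For $x_i\in K$ we have $|X_i-Y^0(t,y_K)|\lss\phi$ by \eqref{abs}. Hence
\[
|D\Psi(X_i)-D\Psi(Y^0(t,y_K))|\lss\phi\Big(\psi_i^{3/2}+\big(\lambda+|Y^0(t,y_K)-z|\big)^{-3}\Big).
\]
By \eqref{weight} and \eqref{stat}, replacing $D\Psi(X_i)$ by $D\Psi(Y^0(t,y_K))$ costs $O_*(\phi^3)$. Every isolated pair of $\cP$ with $\mathbf k\ne0$ survives the thinning. Adding all crowded pairs of $\cP$ to the sum costs $O_*(\phi^3L^3)$. The sum then becomes $\phi^2\sum_KD\Psi(Y^0(t,y_K)):T_K(t)$.

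We insert \eqref{TK} and use that $Y^0$ preserves the Lebesgue measure. The result is
\begin{equation}\label{I23}
I_2+I_3=\phi^2\int\sigma^0:D\Psi+O\big(\phi^2(\theta+\eta_N(t))\big),\qquad\int_0^T\eta_N\,dt\lss C_\theta/L ,
\end{equation}
where $\eta_N$ does not depend on $z$ or $e$.

Put $\sigma=5\phi\rho Dv+\phi^2\sigma^0$. By \eqref{S} and the log-Lipschitz bound on $\cS\sigma$,
\[
-\int\sigma:D\Psi=e\cdot(\chi_\lambda*\cS\sigma)(z)=e\cdot\cS\sigma(z)+O_*(\phi^3).
\]
The term $O_*(\phi\delta)$ in \eqref{I1} is at most $\delta$ for large $N$. Since $u=v+\cS\sigma$, the estimates \eqref{red}, \eqref{exp}, \eqref{I1} and \eqref{I23} prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (b)]
Recall that $\dot X_i=(\chi_R*u_N)(X_i)$. Proposition \ref{prop:second} and \eqref{modulus} give
\[
\delta(t)\le C\int_0^t\delta(s)\,ds+\phi^2\Big(C\theta+\int_0^T\eta_N\,ds\Big)+\frac CN .
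\]
By Gr\"onwall's inequality, $\sup_{t\le T}\delta(t)\le C\theta\phi^2$ with probability tending to one. The constant does not depend on $\theta$, and $\theta$ is arbitrary.
\end{proof}

\section{Convergence of the Fluid Velocity and of the Pair Correlation}\label{sec:fields}

\begin{proof}[Proof of Theorem \ref{fields}]
On $\Omega_N$ we have $\|u_N\|^2\le\|v_N\|^2\ls\|v_N\|_{L^\infty}\ls1$. Hence $\|u_N-\chi_R*u_N\|_{L^2}\ls R=o(\phi^2)$. Proposition \ref{prop:second} and Theorem \ref{main} (b) now give the first assertion.

For the second assertion, a pair contributes only if $|X_i-X_j|\le C_\vartheta R$. By \eqref{rel} this implies $|x_i-x_j|\lss C_\vartheta R$. The pair is therefore near, and $(NR^3)^{-1}\lss C_\vartheta\,\mu(x_i,x_j)$. By \eqref{stat}, the crowded pairs contribute $O_*(C_\vartheta\phi L^3)=o(1)$ to the normalized sum, and the pairs with $|x_i-x_j|<(2+\theta)R$ contribute $O(C_\vartheta\theta)$.

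For all other pairs we use Lemma \ref{lem:track}, \eqref{abs} and the uniform continuity of $\vartheta$. They allow us to replace the summand by $\vartheta(Y_i^0,\xi(t;x_i,\zeta))$ with $\zeta=(x_i-x_j)/R$. Before and after this replacement, the summand vanishes unless $|\zeta|\le C_\vartheta$, and by \eqref{var} there are $O(C_\vartheta N^2R^3)$ such pairs with probability tending to one. We then put the discarded pairs of $\cP$ back, at the same cost as before. Up to $O(C_\vartheta\theta)+o(1)$, the normalized sum equals
\[
\frac1{N^2R^3}\sum_{x,y\in\cP,\ |x-y|>2R}\vartheta\Big(Y^0(t,x),\,\xi\big(t;x,\tfrac{x-y}R\big)\Big).
\]
By \eqref{var} its variance tends to zero. Its mean converges to
\[
\int\rho_0(x)^2\int_{|\zeta|>2}\vartheta\big(Y^0(t,x),\xi(t;x,\zeta)\big)\,d\zeta\,dx ,
\]
which is the claimed limit by the definition of $p$. Letting $\theta\to0$ completes the proof.
\end{proof}

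\end{document}
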